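\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Global existence and blow-up below the ground state]{Degenerate parabolic-parabolic Keller--Segel system: the optimal energy criterion and finite time blow-up without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the degenerate parabolic-parabolic Keller--Segel system in $\R^n$, $n\ge3$, for all exponents $\frac{2n}{n+2}<m<2-\frac2n$. Below the ground state energy, the sign of one explicit functional of the initial density decides whether a solution is global and decays or blows up in finite time. This energy level is optimal, and it is strictly higher than the one given by Sobolev's inequality. We also prove that every global solution, of any energy, is uniformly bounded. No symmetry or moment condition is imposed. The main tool is a superlinear lower bound for the dissipation in terms of the negative free energy.
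\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge3$ and $m_c:=\frac{2n}{n+2}<m<2-\frac2n$. We consider the Cauchy problem
\begin{equation}\label{KS}
\rho_t=\Delta\rho^m-\dv(\rho\nabla c),\qquad c_t=\Delta c-c+\rho,\qquad x\in\R^n,\ t>0,
\end{equation}
for a cell density $\rho$ and a chemical concentration $c$, with initial data
\begin{equation}\label{data}
0\le\rho_0\in L^1\cap L^\infty,\qquad M:=\|\rho_0\|_1>0,\qquad c_0\in H^1,\qquad\nabla c_0\in L^\infty .
\end{equation}
The mass $M$ is conserved. Put $\pi(\rho)=\frac m{m-1}\rho^{m-1}$. The system is a gradient flow with free energy and dissipation
\begin{align*}
\F(\rho,c)&=\int\Big(\frac{\rho^m}{m-1}-\rho c+\frac12|\nabla c|^2+\frac12c^2\Big)dx,\\
\D(\rho,c)&=\int\rho|\nabla(\pi(\rho)-c)|^2dx+\int|\Delta c-c+\rho|^2dx,
\end{align*}
where $\rho\nabla\pi(\rho)$ means $\nabla\rho^m$.

For the parabolic-elliptic system in this range of $m$, criteria separating global existence from blow-up were found by Chen and Wang \cite{CW} and by Kimijima, Nakagawa and Ogawa \cite{KNO}. Blow-up there follows from the second moment identity, which does not close for \eqref{KS}. For \eqref{KS}, Wang, Li and Chen \cite{WLC} proved global existence and boundedness when $\F(\rho_0,c_0)$ and $\|\rho_0\|_{m_c}$ lie below thresholds given by the best Sobolev constant. They left open what happens when the norm exceeds its threshold. The exponent $m=2-\frac2n$ is treated in \cite{BL,LM}.

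Finite time blow-up for fully parabolic systems in higher dimensions goes back to Winkler \cite{W}, who bounded $-\F$ by a sublinear power of $\D$ for radial functions on a ball. Nonlinear diffusion was treated in \cite{CS,HIY,CF}; see also the announcement \cite{LW}. For linear diffusion on a ball, Mizoguchi \cite{Mi} and Lin and Zhang \cite{LZ} proved that radial solutions blow up if their energy is below that of all radial steady states. The energy criteria for finite time blow-up known to us in dimensions $n\ge3$ all require radial symmetry.

Let $G$ be the kernel of $(1-\Delta)^{-1}$, and write $z=x-y$. For a density $\rho$ set
\begin{gather*}
B=\int\rho^m,\qquad K=\frac12\iint G(z)\rho(x)\rho(y),\qquad V=\frac12\iint|z||\nabla G(z)|\rho(x)\rho(y),\\
E=\frac B{m-1}-K,\qquad P=nB-V,
\end{gather*}
and define
\[
\F_M=\inf\{E(\rho):\rho\in\mathcal A_M,\ P(\rho)=0\},\qquad
\mathcal A_M=\{\rho\in L^m:\rho\ge0,\ 0<\|\rho\|_1\le M\}.
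\]

A \emph{solution} on $[0,T)$ is a distributional solution with the given data such that $\rho\ge0$, $\rho\in L^\infty(0,T';L^1\cap L^\infty)$ and $\rho^m\in L^2(0,T';H^1)$ for all $T'<T$, and $c$ is given by Duhamel's formula. Maximal solutions exist by Lemma \ref{local}. Our results apply to every maximal solution, so uniqueness is not needed.

\begin{thm}\label{main}
Assume \eqref{data} and $\F(\rho_0,c_0)<\F_M$. Then $P(\rho_0)\ne0$, and a maximal solution on $[0,T)$ behaves as follows.
\begin{enumerate}
\item[(i)] If $P(\rho_0)>0$, then $T=\infty$, $\sup_t\|\rho(t)\|_\infty<\infty$, and $\|\rho(t)\|_m+\|c(t)\|_{H^1}\to0$ as $t\to\infty$.
\item[(ii)] If $P(\rho_0)<0$, then $T<\infty$ and $\limsup_{t\to T}\|\rho(t)\|_m=\infty$. This case includes all data with negative free energy.
\end{enumerate}
The level $\F_M$ is optimal:
\begin{enumerate}
\item[(iii)] $\F_M$ is the least free energy of a nonzero stationary solution of mass at most $M$. For every $\epsilon>0$ there is a solution of mass $M$ with $P(\rho_0)>0$ and $\F(\rho_0,c_0)<\F_M+\epsilon$ that blows up in finite time.
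\end{enumerate}
\end{thm}

\begin{rem}\label{compare}
Let $S_n$ be the best Sobolev constant, and put
\[
s(\rho)=\|\rho\|_{m_c}^{\frac{2n(m-1)}{n-2}},\qquad
\varphi(s)=\frac{M^{\frac{2n-m(n+2)}{n-2}}}{m-1}\,s-\frac1{2S_n}s^{\frac{n-2}{n(m-1)}} .
\]
Let $s^*$ be the maximum point of $\varphi$. The criterion of \cite{WLC} is $\F(\rho_0,c_0)<\varphi(s^*)$ and $s(\rho_0)<s^*$. We show in Section \ref{var} that
\[
\F_M>\varphi(s^*)\ \text{ for every }M,\qquad \inf_{M>0}\F_M>0,
\]
whereas $\varphi(s^*)\to0$ as $M\to\infty$. Moreover, if $\F(\rho_0,c_0)<\varphi(s^*)$, then $P(\rho_0)$ has the sign of $s^*-s(\rho_0)$. So (i) strictly extends the criterion of \cite{WLC}, and (ii) proves the blow-up expected in \cite[Remark 2.1]{WLC}. Global existence for unbounded $\rho_0\in L^1\cap L^m$ is given in Corollary \ref{rough}.
\end{rem}

Above $\F_M$ we do not classify the initial data, but blow-up in infinite time is excluded at every energy.

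\begin{thm}\label{bounded}
Under \eqref{data}, every global solution satisfies $\sup_{t\ge0}\|\rho(t)\|_\infty<\infty$.
\end{thm}

Both theorems rest on an inequality of Winkler's type for functions without symmetry. Call $(\rho,c)$ \emph{admissible} if $0\le\rho\in L^1\cap L^\infty$, $\rho^m\in H^1$, $c\in H^2$ and $\D<\infty$.

\begin{thm}\label{diss}
Consider admissible pairs with $\|\rho\|_1\le M$ and $\|c\|_{H^{-n}}\le M_1$.
\begin{enumerate}
\item[(a)] For all $A,\epsilon>0$ there is $K_0$ such that $\F\le A$ and $K\ge K_0$ imply $\D\ge K^{1-\epsilon}$.
\item[(b)] There are $\theta=\theta(n,m)\in(0,1)$ and $C=C(n,m,M,M_1)$ such that $-\F\le C(1+\D^\theta)$.
\end{enumerate}
\end{thm}

We now describe the idea of the proof. Put
\begin{equation}\label{kd}
k=\frac2{2-m}\in(2,n),\qquad d=n-k,\qquad\text{so that}\quad m-1=1-\frac2k .
\end{equation}
When $K$ is large, the interaction energy is carried by a set of dimension at most $d$. When $\D$ is not too large, the stress tensor of $\rho$, written in the form of Irving and Kirkwood \cite{IK}, is almost divergence free. This tensor has no sign, but we show that its averages over small cubes are almost positive semidefinite. That step adapts the continuous Steiner symmetrization argument of Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}. Serre's inequality \cite{S} then forces the averages to have rank at most $d$, up to small errors. This is incompatible with very negative energy.

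Section 2 contains the variational structure, which follows the potential well method of Payne and Sattinger \cite{PS}, and the local theory. Theorem \ref{diss} is proved in Section 3, Theorem \ref{main} in Section 4, and Theorem \ref{bounded} in Section 5. The letters $C$ and $\kappa$ denote positive constants that may change from line to line.

\section{Variational structure and weak solutions}

\subsection{The initial criterion}\label{var}

The kernel $G$ is positive, radially decreasing and exponentially decaying, and
\[
G\le C|z|^{2-n},\qquad G\ge\kappa|z|^{2-n}\ \text{ for }|z|\le2,\qquad|\nabla G|\le C(1+|z|^{-1})G .
\]
The function $q(r)=r^{n-1}|G'(r)|$ is bounded and satisfies $q'=-r^{n-1}G<0$. Hence $(n-2)G\le r|G'|\le Cr^{2-n}$. Since $1<\frac m{2m-2}<\frac n{n-2}$, Young's inequality shows that $K$ and $V$ are continuous quadratic forms on $L^m$. They are also continuous on $L^{m_c}$, by the Hardy--Littlewood--Sobolev (HLS) inequality.

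Throughout, $u=G*\rho$ and $w=u-c$. Then
\begin{equation}\label{split}
K=\tfrac12\|u\|_{H^1}^2,\qquad\F(\rho,c)=E(\rho)+\tfrac12\|w\|_{H^1}^2,\qquad\|w\|_{H^2}^2\le\D .
\end{equation}
We also use
\begin{equation}\label{Wdef}
W:=E-\frac P{n(m-1)}=\frac12\iint\omega(|z|)\rho(x)\rho(y),\qquad\omega(r)=\frac{r|G'(r)|}{n(m-1)}-G(r).
\end{equation}
Since $n(m-1)<n-2$ and $q'<0$, the function $\omega$ is positive and strictly decreasing, and $W\ge\kappa(V+K)$. Write $\rho_\lambda(x)=\lambda^n\rho(\lambda x)$.

\begin{lem}\label{ground}
For $\rho\in\mathcal A_M$ there is $\lambda^*>0$ such that $P(\rho_\lambda)=\lambda\partial_\lambda E(\rho_\lambda)$ has the sign of $\lambda^*-\lambda$. Moreover $\inf_M\F_M>0$, and $\F_M$ is attained at a bounded density $\bar\rho$ such that $(\bar\rho,G*\bar\rho)$ is a stationary solution.
\end{lem}

\begin{proof}
Differentiation gives $\lambda\partial_\lambda E(\rho_\lambda)=P(\rho_\lambda)$, and
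\[
\lambda^{-n(m-1)}P(\rho_\lambda)=nB-\frac{\lambda^{n-2-n(m-1)}}2\iint|z|^{2-n}q(|z|/\lambda)\rho(x)\rho(y)
\]
decreases strictly from $nB$ to $-\infty$. This proves the first claim, and shows that
\[
\F_M=\inf_{\rho\in\mathcal A_M}\max_{\lambda>0}E(\rho_\lambda).
\]
As $W(\rho_\lambda)$ is strictly increasing in $\lambda$, we also see that $P(\rho)<0$ implies $W(\rho)>\F_M$. If $P(\rho)=0$, then $nB=V\le CB^{2/m}$. Hence $V\ge\kappa$ and $E=W\ge\kappa$, with $\kappa$ independent of $M$.

By Riesz's rearrangement inequality there is a minimizing sequence of radially decreasing densities with $P=0$. It is bounded in $L^m$, because $W\ge\kappa V=\kappa nB$. It is therefore dominated by $C\min(|x|^{-n},|x|^{-n/m})\in L^{m_c}$. By Helly's theorem a subsequence converges a.e.\ and in $L^{m_c}$ to some $\bar\rho$. Then $V(\bar\rho)>0$, $W(\bar\rho)=\F_M$ and $P(\bar\rho)\le0$. It follows that $P(\bar\rho)=0$, so $\bar\rho$ is a minimizer.

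For $\rho\in\mathcal A_M$ let $\rho^\tau=(1-\tau)\bar\rho+\tau\rho$ and $\lambda=\lambda^*(\rho^\tau)$. Then $\lambda\to1$ as $\tau\downarrow0$, and $E((\rho^\tau)_\lambda)\ge\F_M\ge E(\bar\rho_\lambda)$. Divide the difference by $\tau$ and let $\tau\downarrow0$. With $\bar u=G*\bar\rho$, this gives
\[
\int(\pi(\bar\rho)-\bar u)(\rho-\bar\rho)\ge0\qquad\text{for all }\rho\in\mathcal A_M .
\]
Thus $\pi(\bar\rho)=(\bar u-\mu)_+$ for some $\mu\ge0$, and $\bar u\in H^1$ solves $-\Delta\bar u+\bar u=C(\bar u-\mu)_+^{1/(m-1)}$. Since $\frac1{m-1}<\frac{n+2}{n-2}$, the usual bootstrap gives $\bar u\in W^{1,\infty}$. Hence $\bar\rho$ is bounded and $\nabla\bar\rho^m=\bar\rho\nabla\bar u$.
\end{proof}

We can now verify Remark \ref{compare}. As in \cite{WLC}, the Sobolev and H\"older inequalities give $\F(\rho,c)\ge\varphi(s(\rho))+\frac12\|c\|_2^2$. Taking $c=u$ yields $E(\rho)>\varphi(s(\rho))$ on $\mathcal A_M$. The function $s(\rho_\lambda)$ increases from $0$ to $\infty$, so it equals $s^*$ at some $\lambda_0$, and $E(\rho_{\lambda_0})>\varphi(s^*)$. For $\rho=\bar\rho$ this gives $\F_M>\varphi(s^*)$. If $E(\rho)<\varphi(s^*)$, then $1$ lies outside the interval between $\lambda_0$ and $\lambda^*$, so $P(\rho)$ has the sign of $s^*-s(\rho)$. Finally, $\varphi(s^*)=CM^{-\frac{(n+2)m-2n}{2n-2-nm}}$.

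\subsection{Uniform estimates}

For a solution, linear theory gives $c\in C([0,T);H^1)$, and, locally in time, $c_t,\Delta c\in L^2_tL^2_x$ and $\nabla c\in L^\infty$. It also gives $\|c(t)\|_{H^{-n}}\le\|c_0\|_2+CM$. In particular $\rho_t\in L^2_tH^{-1}_x$ locally in time.

We use the chain rule for convex functionals \cite[Lemme 3.3]{Br} in $H^{-1}$, in the following form. Let $\beta$ be Lipschitz and nondecreasing with $\beta(0)=0$, and let $H(r)=\int_0^r\beta(\tau^m)d\tau$. Then $\int H(\rho)$ is absolutely continuous in $t$, with derivative $\langle\rho_t,\beta(\rho^m)\rangle$.

\begin{lem}\label{energy}
For every solution, $\rho\in C([0,T);L^m)$, the pair $(\rho(t),c(t))$ is admissible for a.e.\ $t$, and $\F$ is locally absolutely continuous with $\frac d{dt}\F=-\D$.
\end{lem}

\begin{proof}
Take $\beta(\rho^m)=(\pi(\rho)-\pi(\eta))_+$ with $\eta>0$. Since $\int\rho|\nabla c|^2\le M\|\nabla c\|_\infty^2$, the integral $\iint_{\{\rho>\eta\}}\rho|\nabla\pi|^2$ is bounded independently of $\eta$ on compact time intervals. Letting $\eta\to0$, we get
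\begin{equation}\label{Bder}
\frac1{m-1}\frac{dB}{dt}=-\int\rho\nabla\pi\cdot\nabla(\pi-c).
\end{equation}
Combine this with $\frac d{dt}\int\rho c=\langle\rho_t,c\rangle+\int\rho c_t$ and $\frac12\frac d{dt}\|c\|_{H^1}^2=\int(\rho-c_t)c_t$ to obtain the energy identity. Weak continuity of $\rho$ and continuity of $B$ give strong continuity in $L^m$.
\end{proof}

\begin{lem}\label{sup}
Let $\Lambda$, $b$ and $\bar B$ be the suprema over $[0,T']$ of $\|\rho\|_\infty$, $\|\nabla c\|_\infty$ and $B$. Then
\begin{equation}\label{DG}
\Lambda\le2\|\rho_0\|_\infty\qquad\text{or}\qquad\Lambda^{m+n(m-1)}\le C\bar Bb^n .
\end{equation}
Consequently $\Lambda$ is bounded in terms of $\bar B$, $\|\rho_0\|_\infty$ and $\|\nabla c_0\|_\infty$, independently of $T'$.
\end{lem}

\begin{proof}
Suppose $\Lambda>2\|\rho_0\|_\infty$. For $\tau\ge\Lambda/2$ put $v=(\rho-\tau)_+$ and $\alpha(\tau)=\sup_t|\{\rho(t)>\tau\}|$. Testing the equation with $v$ gives
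\[
\frac d{dt}\|v\|_2^2+\kappa\Lambda^{m-1}\|\nabla v\|_2^2\le C\Lambda^{3-m}b^2\alpha(\tau).
\]
By Sobolev's inequality, $\|v\|_2^2\le C\alpha(\tau)^{2/n}\|\nabla v\|_2^2$. Since $v(0)=0$, we obtain
\[
(\tau'-\tau)^2\alpha(\tau')\le C\Lambda^{4-2m}b^2\alpha(\tau)^{1+2/n}\qquad\text{for }\tau'>\tau .
\]
The De Giorgi--Stampacchia iteration shows that $\alpha$ vanishes at $\Lambda/2+C\Lambda^{2-m}b\,\alpha(\Lambda/2)^{1/n}$. This number is therefore at least $\Lambda$. Together with $\alpha(\Lambda/2)\le C\bar B\Lambda^{-m}$, this proves \eqref{DG}.

By Duhamel's formula,
\begin{equation}\label{grad}
b\le\|\nabla c_0\|_\infty+C\int_0^{T'}t^{-\frac12}\min\{\Lambda,\,t^{-\frac n{2m}}\bar B^{\frac1m}\}\,dt\le\|\nabla c_0\|_\infty+C\bar B^{\frac1n}\Lambda^{1-\frac mn}.
\end{equation}
Insert this in \eqref{DG}. The last claim follows because $m>m_c$ is equivalent to $m+n(m-1)>n-m$.
\end{proof}

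\subsection{The regularized problem and local existence}

\begin{lem}\label{local}
Under \eqref{data} there is a solution on $[0,T_0]$. The time $T_0$ and the bounds for $\rho$ in $L^\infty$, $\rho^m$ in $L^2_tH^1_x$ and $\rho_t$ in $L^2_tH^{-1}_x$ depend only on $M$, $\|\rho_0\|_\infty$ and $\|\nabla c_0\|_\infty$. Maximal solutions exist, and $T<\infty$ implies $\limsup_{t\to T}\|\rho(t)\|_m=\infty$.
\end{lem}

\begin{proof}
Similarly to \cite{WLC}, mollify the data and replace the first equation by
\[
\rho_t=\Delta(\rho+\varepsilon)^m-\dv(\rho\nabla J_\varepsilon*c),
\]
where $J_\varepsilon$ is a mollifier. This problem is uniformly parabolic, and conservation of mass bounds its drift with all spatial derivatives. It therefore has a global smooth nonnegative solution. The proofs of \eqref{DG} and \eqref{grad} apply unchanged. We have $\bar B\le M\Lambda^{m-1}$ and $b\le\|\nabla c_0\|_\infty+C\sqrt{T'}\Lambda$, so a continuity argument bounds $\Lambda$ and $b$ on an interval $[0,T_0]$ as stated.

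Testing with $(\rho+\varepsilon)^m-\varepsilon^m$ gives the other two bounds. By the Aubin--Lions--Dubinski\u\i\ lemma \cite{CJL}, a subsequence of the densities converges a.e., and the limit is a solution. Repeating the construction gives a maximal solution. If $T<\infty$ and $\|\rho\|_m$ stays bounded, Lemma \ref{sup} allows us to restart at time $T$, which contradicts maximality.
\end{proof}

\section{The lower bound for the dissipation}

In this section $(\rho,c)$ is as in Theorem \ref{diss}, and constants may depend on $M$ and $M_1$. For a cube $Q$ we write $r_Q$ for its side, and $B_Q$, $K_Q$, $u_Q$ for the quantities associated with $\rho1_Q$. The eigenvalues of a symmetric matrix $A=A_+-A_-$ are denoted by $\lambda_1(A)\ge\dots\ge\lambda_n(A)$.

\subsection{The stress tensor}

Define the integrable tensors
\[
\Theta=\frac12\iint\rho(x)\rho(y)\frac{|\nabla G(z)|}{|z|}\,z\otimes z\int_0^1\delta_{y+\tau z}\,d\tau\,dx\,dy\ge0,\qquad S=\Theta-\rho^m\,\mathrm{Id},
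\]
and write $S(Q)=\int_QS$. Put
\[
f=\nabla\rho^m-\rho\nabla u=\rho\nabla(\pi-c)-\rho\nabla w .
\]
Integrating along the segments $[y,x]$ and using that $\nabla G$ is odd, we find
\begin{equation}\label{div}
\int S:\nabla X=\int f\cdot X\quad\text{for all }X\in W^{1,\infty},\qquad\qquad\int\tr S=-P .
\end{equation}
By \eqref{split} and Sobolev's inequality,
\begin{equation}\label{f1}
\|f\|_1\le C(1+\|\rho\|_{m_c})\sqrt\D .
\end{equation}
Since $\int\rho X\cdot\nabla w=\langle u,X\cdot\nabla w\rangle_{H^1}$, we also have
\begin{equation}\label{f2}
\Big|\int f\cdot X\Big|\le C(1+\sqrt K)\sqrt\D\,\|X\|_\infty+C\sqrt K\|w\|_{H^1}\|\nabla X\|_\infty .
\end{equation}
Interpolation between $H^{-n}$ and $H^2$ gives $\|w\|_{H^1}^2\le C\D^{\frac{n+1}{n+2}}$.

The Fourier transform of $-z\otimes\nabla G$ is $\hat G\,\mathrm{Id}-2\hat G^2\xi\otimes\xi$. Hence
\[
\int\Theta=K\,\mathrm{Id}-\int\nabla u\otimes\nabla u ,
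\]
and in particular $\|S\|_1\le C(K+B)$. Apply the same identity to $\rho1_Q$. Since $Q$ is convex,
\[
S(Q)\ge(K_Q-B_Q)\,\mathrm{Id}-\int\nabla u_Q\otimes\nabla u_Q .
\]
The last matrix is positive semidefinite with trace at most $2K_Q$. Averaging the $n-j+1$ smallest eigenvalues gives
\begin{equation}\label{eig}
\lambda_j(S(Q))\ge\Big(1-\frac2{n-j+1}\Big)K_Q-B_Q .
\end{equation}

\subsection{Almost positivity of the averaged stress}

If a grid of side $r$ is translated uniformly at random, it separates $x$ from $y$ with probability at most $\sqrt n|z|/r$. We write $\mathbb E$ for the mean over translations, and $de$ for normalized measure on the unit sphere.

\begin{lem}\label{steiner}
Let $0<s\le r\le1$, and let $\G$ be a randomly translated grid of side $r$. Then
\[
\mathbb E\sum_{Q\in\G}\int(e\cdot S(Q)e)_-\,de\le C\Big(\frac sr(B+K)+\Big(\frac{BK}{s^2}\Big)^{\frac{m-1}m}+s\|f\|_1\Big).
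\]
\end{lem}

\begin{proof}
Fix the grid and a unit vector $e$. On a.e.\ line parallel to $e$ the function $\rho^m$ is in $H^1$, so $\rho$ is continuous there and tends to $0$ at infinity. For $0<h<\rho(x)$ let $I_h(x)$ be the component of $\{\rho>h\}$ on this line that contains $x$. Call it \emph{short} if it has length at most $s$ and lies in a single cube of $\G$.

Let $\mu(x,h)$ be the $e$-coordinate of the midpoint of $I_h(x)$ if this interval is short, and let $\mu(x,h)=x\cdot e$ otherwise. Put
\[
\xi(x,h)=x\cdot e-\mu(x,h),\qquad\Xi(x)=\int_0^{\rho(x)}\xi(x,h)\,dh .
\]
Then $|\Xi|\le s\rho$.

\emph{Step 1: the attraction.} We claim that
\begin{equation}\label{attr}
e\cdot\Theta(Q)e\ge-\int_Q\Xi\,\partial_eu_Q .
\end{equation}
The left side is at least
\[
-\frac12\iint_{Q\times Q}\int_0^{\rho(x)}\!\!\int_0^{\rho(y)}\partial_eG(z)\,(z\cdot e)\,dh'\,dh\,dx\,dy .
\]
Write $z\cdot e=(\xi-\xi')+(\mu-\mu')$, where primes refer to $(y,h')$. The term $\xi-\xi'$ gives the right side of \eqref{attr}, because $\partial_eG$ is odd.

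For the other term, fix $h$, $h'$ and two distinct lines. On each line, the level set in $Q$ splits into short intervals and the remaining points, which we regard as intervals of length zero. The average of $\partial_eG(x-y)$ over a pair of such intervals is $\psi'(\mu-\mu')$. Here $\psi$ is the convolution of the restriction of $G$ to a line with the uniform probability measures on two centered intervals. This function is even and nonincreasing on $(0,\infty)$. Hence $-(\mu-\mu')\psi'(\mu-\mu')\ge0$, which proves \eqref{attr}.

\emph{Step 2: the pressure.} We have $\rho=h$ at both ends of a short interval $I$ of level $h$. Therefore
\[
-\int_I\xi\,\partial_e\pi(\rho)=\int_I\big(\pi(\rho)-\pi(h)\big).
\]
Note also that $\int_0^\rho(\pi(\rho)-\pi(h))\,dh=\rho^m$.

Let $Z$ be the set of points within distance $s$ of the faces of the grid. If $x\notin Z$ and $I_h(x)$ is not short, then $I_h(x)$ contains one of the two segments $x\pm[0,s/2]e$. In that case
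\[
h\le g_e(x):=\frac4s\int_{s/4}^{s/2}\big(\rho(x+\tau e)+\rho(x-\tau e)\big)\,d\tau .
\]
Since $\nabla\rho^m\in L^1$, Fubini's theorem applies and gives
\begin{equation}\label{press}
-\int_Q\Xi\,\partial_e\pi(\rho)\ge B_Q-\int_Q\pi(\rho)g_e-\int_{Q\cap Z}\rho^m .
\end{equation}

\emph{Step 3: the errors.} Where $\rho>0$ we have $\nabla u_Q=\nabla\pi(\rho)-f/\rho-\nabla G*(\rho1_{Q^c})$. Thus \eqref{attr} and \eqref{press} yield
\[
\sum_Q(e\cdot S(Q)e)_-\le\int\pi(\rho)g_e+\int_Z\rho^m+s\|f\|_1+s\sum_Q\int_Q\int_{Q^c}|\nabla G(z)|\rho(x)\rho(y).
\]
The second term has mean at most $2nBs/r$. The last term has mean at most $CKs/r$, because $|\nabla G(z)|\min(1,|z|/r)\le CG(z)/r$.

For the first term, $\int g_e\,de\le C\tilde\rho$, where $\tilde\rho(x)=s^{-n}\int_{|x-y|<s}\rho(y)\,dy$. We have $\|\tilde\rho\|_1\le CM$ and
\[
\|\tilde\rho\|_2^2\le Cs^{-n}\iint_{|z|<2s}\rho(x)\rho(y)\le CK/s^2 .
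\]
Interpolation gives $\|\tilde\rho\|_m\le C(K/s^2)^{(m-1)/m}$, and H\"older's inequality finishes the proof.
\end{proof}

\subsection{The rank of the stress on small sets}

Serre \cite[Theorem 2.3]{S} proved that a smooth, compactly supported, positive semidefinite tensor $A$ on $\R^j$, $j\ge2$, satisfies
\[
\int(\det A)^{\frac1{j-1}}\le C\|\dv A\|_1^{\frac j{j-1}} .
\]
By H\"older's inequality, for every measurable $U\subset\R^j$,
\begin{equation}\label{serre}
\int_U(\det A)^{1/j}\le C|U|^{1/j}\|\dv A\|_1 .
\end{equation}
For $j=1$, \eqref{serre} is elementary. We deduce a quantitative relative of the dimension estimates of \cite{ADHR}.

\begin{lem}\label{rank}
Let $L\ge2$, $N\ge1$ and $1\le j\le n$ be integers, and let $0<\eta\le1$. Let $\G_0,\dots,\G_{N+1}$ be nested grids of sides $r_i=RL^{-i}$. Let $T$ be a symmetric tensor such that $\|T\|_1\le1$,
\[
\sum_{Q\in\G_{N+1}}|T(Q)_-|\le\frac1L,\qquad\Big|\int T:\nabla X\Big|\le\frac{\|X\|_\infty}R+\frac{\|\nabla X\|_\infty}L\quad\text{for all }X\in C_c^\infty .
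\]
If $\Q\subset\G_0\cup\dots\cup\G_N$ is a family of disjoint cubes with $\sum_{Q\in\Q}r_Q^j<\eta^NR^j$, then
\[
\sum_{Q\in\Q}\lambda_j(T(Q))\le C(n)N\eta^{1/j}.
\]
\end{lem}

\begin{proof}
Let $\Sigma=\sum_{Q\in\G_{N+1}}T(Q)_+\delta_{x_Q}$, where $x_Q$ is the center of $Q$. Then $T(Q)\le\Sigma(Q)$ for every cube of the grids, and
\[
\Big|\int\nabla X:d\Sigma\Big|\le C\big(R^{-1}\|X\|_\infty+L^{-1}\|\nabla X\|_\infty+r_{N+1}\|\nabla^2X\|_\infty\big).
\]
For $1\le i\le N$ let $\Sigma_i$ be the convolution of $\Sigma$ with a radial mollifier of scale $r_i$ that is at least $\kappa r_i^{-n}$ on $\{|x|\le\sqrt n\,r_i\}$. Then
\begin{equation}\label{Sigma}
\|\Sigma_i\|_1\le C,\qquad\|\dv\Sigma_i\|_1\le\frac C{r_{i-1}},\qquad\Sigma_i\ge\kappa r_i^{-n}\Sigma(Q)\ \text{ on each }Q\in\G_i .
\end{equation}

For $A\ge0$ put $\Phi(A)=\sum_Y(\det A_Y)^{1/j}$, where $Y$ runs over the coordinate $j$-planes and $A_Y$ is the corresponding principal block. The function $\Phi$ is concave and homogeneous of degree one, hence superadditive and monotone. Moreover $\Phi(A)\ge\lambda_j(A)$, since $\sum_Y\det A_Y\ge\lambda_1\cdots\lambda_j$.

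\emph{Selection of cubes.} Starting from level $N$, call a cube of $\G_i$ \emph{marked} if it belongs to $\Q$, or if $i<N$ and more than $\eta L^j$ of its children are marked. By induction, a marked cube of $\G_i$ contains cubes of $\Q$ with $\sum r_Q^j\ge\eta^{N-i}r_i^j$. So no cube of $\G_0$ is marked. Each cube of $\Q$ therefore lies in a marked cube whose parent is unmarked. By superadditivity it suffices to prove, for each $1\le i\le N$, that
\begin{equation}\label{level}
\sum_{\substack{Q'\in\G_{i-1}\\ \text{unmarked}}}\ \sum_{\substack{Q\subset Q',\ Q\in\G_i\\ \text{marked}}}\Phi(\Sigma(Q))\le C\eta^{1/j}.
\end{equation}

\emph{Projection.} Fix an unmarked $Q'\in\G_{i-1}$ and a plane $Y$. Let $\Omega$ be the union of the marked children of $Q'$, and let $U$ be its projection onto $Y$. Then $|U|\le\eta r_{i-1}^j$. Take a smooth cutoff $\chi\ge0$ that equals $1$ on $Q'$, is supported in $3Q'$, and has $|\nabla\chi|\le C/r_{i-1}$. Define
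\[
A(y)=\int_{Y^\perp}(\chi\Sigma_i)_Y(y+y')\,dy',\qquad y\in Y .
\]
Derivatives along $Y^\perp$ integrate to zero, so $\|\dv A\|_1\le\|\dv(\chi\Sigma_i)\|_1$. Superadditivity and \eqref{serre} give
\[
\int_\Omega(\det(\Sigma_i)_Y)^{1/j}\le\int_U(\det A)^{1/j}\le C\eta^{1/j}\int_{3Q'}\big(r_{i-1}|\dv\Sigma_i|+|\Sigma_i|\big).
\]
Summing over $Y$ and $Q'$ and using \eqref{Sigma}, we obtain \eqref{level}.
\end{proof}

\subsection{Concentration and the proof of Theorem \ref{diss}}

Recall $k$ and $d$ from \eqref{kd}.

\begin{prop}\label{key}
Let $j$ be an integer with $d\le j\le d+1$, and let $\sigma<\frac{j-d}{4nj}$. There is $\delta'=\delta'(n,m,j,\sigma)\in(0,1)$ with the following property. If $K$ is sufficiently large, $B\le2K$ and $\D\le K^{1+2\sigma}$, then
\[
\Big(1-\frac2{n-j+1}\Big)K-B\le CK^{1-\delta'} .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the scales.} Put
\[
\ell=K^{-\frac1{k-2}},\qquad r_*=K^{-\frac1{2n}},\qquad a=\frac{nm}{2(m-1)}\ge n,\qquad L=\lfloor K^\delta\rfloor .
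\]
Below, $\delta>0$ is required finitely many times to be small in terms of $n,m,j,\sigma$. After that, $K$ is taken large.

Choose the integer $N$ so that $R:=L^{N+1+2a}\ell$ lies in $(K^{-\sigma}/L,\,K^{-\sigma}]$, and put $r_i=RL^{-i}$. Thus $r_{N+1}=L^{2a}\ell$. Since $\ell\le K^{-1/n}$ and $\sigma<\frac1{4n}$, for small $\delta$ we have
\[
r_N\le r_*,\qquad L^2r_*\le R,\qquad1\le N\le N_0,
\]
where $N_0$ does not depend on $K$. Constants may depend on $N_0$. Take nested grids $\G_i$ of sides $r_i$, with a common translation uniformly distributed in $[0,R)^n$.

\emph{Step 2: the hypotheses of Lemma \ref{rank}.} We have $\|S\|_1\le CK$. Also $\sqrt{K\D}\le K/R$, and for small $\delta$,
\[
\|w\|_{H^1}^2\le CK^{(1+\frac1{2n})\frac{n+1}{n+2}}\le K/L^2 .
\]
So \eqref{div} and \eqref{f2} give
\begin{equation}\label{hyp1}
\Big|\int S:\nabla X\Big|\le CK\big(R^{-1}\|X\|_\infty+L^{-1}\|\nabla X\|_\infty\big).
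\end{equation}

Apply Lemma \ref{steiner} to $\G_{N+1}$ with $s=L^a\ell$. Its first error term is at most $CKL^{-a}$. Because $K/\ell^2=K^{1/(m-1)}$, the second is at most $CKL^{-2a(m-1)/m}=CKL^{-n}$. For the third, interpolation gives $\|\rho\|_{m_c}\le CK^{\frac{n-2}{2n(m-1)}}$. By \eqref{f1}, for small $\delta$,
\[
s\|f\|_1\le CL^aK^{1+\sigma-\frac1{n(m-1)}}\le CKL^{-n}.
\]
For any symmetric matrix $A$, integration over a cap of radius $1/L$ around its lowest eigenvector gives
\[
|A_-|\le CL^{-1}|A|+CL^{n-1}\int(e\cdot Ae)_-\,de .
\]
Consequently
\begin{equation}\label{hyp2}
\mathbb E\sum_{Q\in\G_{N+1}}|S(Q)_-|\le CK/L .
\end{equation}

\emph{Step 3: a small family of cubes.} Let $\beta=n+2-2n/m$. Call a cube $Q\in\G_i$ \emph{heavy} if either
\begin{itemize}
\item $i<N$, $r_i\le L^2r_*$ and $\int_Q\rho\ge L^{-2n}r_i^d$; or
\item $i=N$ and $r_N^\beta B_Q^{2/m-1}\ge1/L$.
\end{itemize}
Let $\Q$ be the family of maximal heavy cubes.

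At each level $i<N$ the heavy cubes satisfy $\sum r_Q^d\le ML^{2n}$. At level $N$ we use $\frac m{2-m}=k-1$ and $\beta(k-1)=2k-n-2$ to get
\[
\sum r_Q^d\le B\,(Lr_N^\beta)^{k-1}r_N^d\le2L^{k-1}Kr_N^{k-2}=2L^{k-1+(2a+1)(k-2)} .
\]
All heavy cubes have side at most $L^2r_*$, and $j\ge d$. So, with an exponent $C_1=C_1(n,m)$,
\[
R^{-j}\sum_{Q\in\Q}r_Q^j\le CL^{C_1}K^{-2\nu},\qquad2\nu:=\frac{j-d}{2n}-j\sigma>0 .
\]
For small $\delta$ and large $K$ this gives
\begin{equation}\label{hyp3}
\sum_{Q\in\Q}r_Q^j<\eta^NR^j,\qquad\eta:=K^{-\nu/N_0}.
\end{equation}

\emph{Step 4: these cubes carry the interaction energy.} We claim that
\begin{equation}\label{carry}
\mathbb E\Big(K-\sum_{Q\in\Q}K_Q\Big)\le CK/L .
\end{equation}
Pairs $(x,y)$ with $|z|>r_*$ contribute at most $CM^2r_*^{2-n}\le C\sqrt K$ to $K$. To any other pair assign the largest level $i\le N$ with $r_i\ge L|z|$. The grid $\G_i$ separates the pair with probability at most $\sqrt n/L$. So the separated pairs contribute at most $CK/L$ on average. It remains to bound the pairs that lie in a common cube of their level which is not heavy.

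If $i<N$, then $|z|>r_i/L^2$, and in particular $r_i\le L^2r_*$. These pairs contribute at most
\[
C(r_i/L^2)^{2-n}\sum_{Q\text{ not heavy}}\Big(\int_Q\rho\Big)^2\le CML^{-4}r_i^{2-k}\le CL^{-4}K,
\]
since $r_i\ge\ell$. If $i=N$, the HLS and H\"older inequalities give $K_Q\le Cr_N^\beta B_Q^{2/m}\le CB_Q/L$ for each cube that is not heavy. The sum over these cubes is at most $CK/L$. This proves \eqref{carry}.

\emph{Step 5: conclusion.} The quantities averaged in \eqref{hyp2} and \eqref{carry} are nonnegative, so there is a translation for which both are at most $CK/L$. By \eqref{hyp1} and \eqref{hyp3}, Lemma \ref{rank} applies to $T=S/(CK)$. Together with \eqref{eig}, it gives
\[
\Big(1-\frac2{n-j+1}\Big)K-B\le\sum_{Q\in\Q}\lambda_j(S(Q))+\frac{CK}L\le CK\Big(\eta^{1/j}+\frac1L\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{diss}]
(a) By \eqref{split}, $B\le(m-1)(K+A)$, which is at most $2K$ for large $K$. Take $j=\lceil d\rceil$ and $\sigma=-\epsilon/2$. Since $j<d+1$, we have $1-\frac2{n-j+1}>m-1$. If $\D\le K^{1-\epsilon}$, Proposition \ref{key} therefore gives $\kappa K\le A+CK^{1-\delta'}$. This is false for large $K$.

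(b) We may assume that $y=-\F$ is large. Then $K\ge y$ and $B\le(m-1)K$. Take $j=\lfloor d\rfloor+1$ and $\sigma=\frac{j-d}{8nj}>0$. If $\D>K^{1+2\sigma}$, then $\D\ge y^{1+2\sigma}$. Otherwise, since $1-\frac2{n-j+1}\ge m-1$, Proposition \ref{key} gives
\[
(m-1)y\le(m-1)K-B\le CK^{1-\delta'}.
\]
Part (a) with $\epsilon=\delta'/2$ then yields $\D\ge K^{1-\delta'/2}\ge\kappa y^{1+\delta'/2}$.
\end{proof}

\section{Global existence, blow-up and optimality}

\subsection{States of small dissipation}

\begin{lem}\label{PSlem}
Consider densities with $\|\rho\|_1\le M$ and $B\le\bar B$, and fix a grid of unit cubes.
\begin{enumerate}
\item[(a)] For every $\epsilon>0$ there are $A,\tau>0$ with the following property. The pairs $(x,y)$ for which $|z|>A$, or for which $x$ lies in a cube with $B_Q<\tau$, contribute at most $\epsilon$ to $V$.
\item[(b)] Along any sequence of admissible pairs with $\D\to0$ we have $\liminf P\ge0$.
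\end{enumerate}
\end{lem}

\begin{proof}
(a) The pairs with $|z|>A$ contribute at most $M^2\sup_{|z|>A}|z||\nabla G|$, which is small for large $A$. Two cubes $Q,Q'$ contribute at most $C(B_QB_{Q'})^{1/m}$. By the Cauchy--Schwarz inequality, the remaining pairs in question contribute at most
\[
C_A\Big(\sum_{B_Q<\tau}B_Q^{2/m}\Big)^{1/2}\Big(\sum_QB_Q^{2/m}\Big)^{1/2}\le C_A\tau^{\frac1m-\frac12}\bar B^{\frac12+\frac1m},
\]
which is small for small $\tau$.

(b) Let $U$ be the projection onto the $x_l$-axis of the $A$-neighborhood of the cubes with $B_Q\ge\tau$. There are at most $\bar B/\tau$ such cubes, so $|U|$ is bounded along the sequence. Use $X=e_l\int_{-\infty}^{x_l}1_U$ in \eqref{div}. By \eqref{f1},
\[
\int_{\{x_l\in U\}}S_{ll}\le|U|\,\|f\|_1\to0 .
\]
By (a), $\int_{\{x_l\notin U\}}S_{ll}\le\int_{\{x_l\notin U\}}\tr\Theta\le\epsilon$. Summing over $l$ gives $\limsup(-P)\le n\epsilon$.
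\end{proof}

If $\rho\in L^1\cap L^\infty$ and $\nabla\rho^m=\rho\nabla G*\rho$, then $S$ is integrable and divergence free. Testing with cutoffs of $X=x$ gives
\begin{equation}\label{poho}
P(\rho)=0 .
\end{equation}

\subsection{The proof of Theorem \ref{main}}

Put $\F_0=\F(\rho_0,c_0)$. By \eqref{split} and Lemma \ref{energy}, $E(\rho(t))\le\F_0<\F_M$ for all $t$. Hence $P(\rho(t))$ never vanishes, and by continuity it keeps its initial sign.

\begin{proof}[Proof of (i)]
By \eqref{Wdef},
\begin{equation}\label{coer}
\kappa K+\tfrac12\|w\|_{H^1}^2\le W+\tfrac12\|w\|_{H^1}^2\le\F(t)\le\F_0 .
\end{equation}
So $K$ and $B=(m-1)(E+K)$ are bounded. Lemmas \ref{sup} and \ref{local} give $T=\infty$ and the uniform bound for $\|\rho\|_\infty$.

Since $\F\ge0$, there are times $t_i\to\infty$ at which the solution is admissible and $\D\to0$. At these times $\|f\|_1\to0$, and
\begin{equation}\label{BV}
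\|\nabla\rho^m\|_1\le\|f\|_1+\|\rho\|_2\|\nabla u\|_2\le o(1)+C\sqrt K .
\end{equation}

Suppose that $K(\rho(t_i))\not\to0$. Since $V\ge(n-2)K$, Lemma \ref{PSlem}(a) provides, along a subsequence, unit cubes with $B_Q\ge\tau$. Translate them to the origin. By \eqref{BV}, a further subsequence of the densities converges a.e.\ and boundedly to some $\rho_\infty\in\mathcal A_M$. As $\nabla G\in L^1$, the limit satisfies $\nabla\rho_\infty^m=\rho_\infty\nabla G*\rho_\infty$. By \eqref{poho} and Fatou's lemma,
\[
\F_M\le E(\rho_\infty)=W(\rho_\infty)\le\liminf W(\rho(t_i))\le\F_0,
\]
a contradiction.

Thus $K\to0$ along $t_i$. By \eqref{BV}, Sobolev's inequality and interpolation with the mass, $B\to0$ along $t_i$ as well. Then \eqref{split} gives $\F(t_i)\to0$. By monotonicity $\F(t)\to0$, and \eqref{coer} gives the stated decay.
\end{proof}

\begin{proof}[Proof of (ii)]
Since $P<0$, we have $W>\F_M$, as shown in the proof of Lemma \ref{ground}. Hence
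\begin{equation}\label{gap}
P(\rho(t))=n(m-1)(E-W)\le-n(m-1)(\F_M-\F_0)<0 .
\end{equation}
We claim that $\D\ge\kappa$ at all admissible times. Otherwise $\D\to0$ along some sequence of such times. By Theorem \ref{diss}(a), $K$ is bounded along this sequence, and hence so is $B$. Then Lemma \ref{PSlem}(b) contradicts \eqref{gap}.

Suppose $T=\infty$. Then $y=-\F\ge\kappa t-\F_0\to\infty$. By Theorem \ref{diss}(b), $y'\ge\kappa y^{1/\theta}$ for a.e.\ large $t$, which is impossible on a half-line. So $T<\infty$, and Lemma \ref{local} gives the blow-up of the $L^m$ norm. Finally, $\F_0<0$ implies $E(\rho_0)<0\le W(\rho_0)$, so $P(\rho_0)<0$.
\end{proof}

\begin{proof}[Proof of (iii)]
A stationary solution has $\D=0$, so $c=u$ and $f=0$. The first claim then follows from \eqref{poho} and Lemma \ref{ground}.

For the second, let $\zeta\ge0$ be bounded with mass $M-\|\bar\rho\|_1$. Put $\varrho=\bar\rho_\lambda+\zeta_\mu$, with $\lambda>1$ close to $1$ and then $\mu$ small. This gives bounded densities $\varrho$ of mass $M$, arbitrarily close to $\bar\rho$ in $L^m$, with $E(\varrho)<\F_M$ and $P(\varrho)<0$.

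For $0<\vartheta<1$ consider the data
\[
\rho_0^i=\alpha_i(1+\vartheta\sin(ix_1))\varrho,\qquad c_0=G*\varrho,\qquad i\in\mathbb N,
\]
where $\alpha_i\to1$ makes the mass equal to $M$. Let $1+\gamma_\vartheta>1$ be the mean of $(1+\vartheta\sin)^m$. By the Riemann--Lebesgue lemma,
\[
\F(\rho_0^i,c_0)\to E(\varrho)+\frac{\gamma_\vartheta B(\varrho)}{m-1},\qquad P(\rho_0^i)\to P(\varrho)+n\gamma_\vartheta B(\varrho).
\]
Choose $\vartheta$ small, and then $\varrho$ close to $\bar\rho$. For large $i$ we get $\F(\rho_0^i,c_0)<\F_M+\epsilon$ and $P(\rho_0^i)>0$.

The solutions given by Lemma \ref{local} obey uniform bounds on a common time interval. Their tails are uniformly small in $L^1$, because $\frac d{dt}\int\rho\,\chi(x/R)=O(1/R)$ for a smooth cutoff $\chi$. So a subsequence converges in $L^m\times H^1$, at a.e.\ time, to a solution with data $(\varrho,G*\varrho)$. This limit satisfies $\F<\F_M$ and $P<0$ at all times. For large $i$ in the subsequence, the $i$-th solution therefore satisfies both inequalities at some positive time. By (ii), it blows up in finite time.
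\end{proof}

\subsection{Unbounded initial densities}

\begin{cor}\label{rough}
Replace $\rho_0\in L^\infty$ by $\rho_0\in L^m$ in \eqref{data}. If $\F(\rho_0,c_0)<\F_M$ and $P(\rho_0)>0$, then \eqref{KS} has a global distributional solution with $\rho\in L^\infty(0,\infty;L^1\cap L^m)$. For every $T$ and $r=\min\{2,\frac{2m}{3-m}\}$, it satisfies
\[
\nabla\rho\in L^2(0,T;L^r),\qquad\rho_t\in L^2(0,T;W^{-1,\frac{2m}{m+1}}).
\]
\end{cor}

\begin{proof}
The level $\F_M$ is nonincreasing in $M$, so Theorem \ref{main}(i) applies to the data $(\min(\rho_0,i),c_0)$ for large $i$. By \eqref{coer}, the quantities $B$, $\|c\|_{H^1}$ and $\int_0^\infty\D\,dt$ are bounded uniformly in $i$. This bounds $\rho_t$ as stated.

Write $c=e^{t(\Delta-1)}c_0+c^1$. Maximal regularity \cite{HP} gives $\|\Delta c^1\|_{L^{m+1}_{t,x}}\le C\|\rho\|_{L^{m+1}_{t,x}}$. Hence \eqref{Bder} yields
\[
\int_0^T\!\!\int\rho|\nabla\pi|^2\le C_T+C\int_0^T\!\!\int\rho^{m+1}.
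\]
Since $m>m_c$ and $B$ is bounded, the Gagliardo--Nirenberg inequality gives $\int\rho^{m+1}\le\epsilon\int\rho|\nabla\pi|^2+C_\epsilon$. So $\rho^{m+1}$, $\rho|\nabla\pi|^2$ and $\rho|\nabla c|^2$ are bounded in $L^1((0,T)\times\R^n)$.

If $m\le\frac32$, the bound for $\nabla\rho$ follows from $|\nabla\rho|=C\rho^{3/2-m}\sqrt\rho\,|\nabla\pi|$. If $m>\frac32$, test the equation with $\rho^{2-m}$, truncated as in Lemma \ref{energy}. This gives
\[
\iint|\nabla\rho|^2\le C+C\iint\rho^{4-2m}|\nabla c|^2\le C+C\iint(1+\rho)|\nabla c|^2\le C_T .
\]
By the Aubin--Lions lemma and the $L^{m+1}$ bound, a subsequence of the densities converges strongly in $L^2_{\rm loc}$. As $\nabla c$ converges weakly in $L^2_{\rm loc}$, we can pass to the limit.
\end{proof}

\section{The uniform bound for global solutions}

\begin{proof}[Proof of Theorem \ref{bounded}]
By Theorem \ref{main}(ii), a global solution has $\F(t)\ge0$ for all $t$. Hence $\int_0^\infty\D\,dt<\infty$. By Theorem \ref{diss}(a) there is $K_0>0$ such that $\D\ge1$ at a.e.\ time at which $K\ge K_0$. In particular the set $\{t:K\ge K_0\}$ has finite measure.

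Suppose that the continuous function $K(\rho(t))$ is unbounded. Then there are infinitely many disjoint time intervals on which it passes from $K_0$ to $2K_0$ while staying between these values. On these intervals $B\le(m-1)(\F_0+2K_0)$.

Approximate $G$ in $L^{m/(2m-2)}$ by an even kernel $G^\flat\in C_c^\infty$, and let $K^\flat$ be the corresponding interaction energy. By Young's inequality we can arrange that $|K-K^\flat|\le K_0/4$ on all these intervals. There the first equation of \eqref{KS} gives
\[
\Big|\frac{dK^\flat}{dt}\Big|\le\|\nabla G^\flat\|_\infty M^{3/2}\sqrt\D\le C\D .
\]
Each interval therefore contributes at least $K_0/(2C)$ to $\int_0^\infty\D\,dt$, which is a contradiction. So $K$ is bounded, hence so is $B$, and Lemma \ref{sup} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, Geom. Funct. Anal. 29 (2019), 639--658.

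\bibitem{BL} A. Blanchet and Ph. Lauren\c cot, The parabolic-parabolic Keller--Segel system with critical diffusion as a gradient flow in $\R^d$, $d\ge3$, Comm. Partial Differential Equations 38 (2013), 658--686.

\bibitem{Br} H. Brezis, Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert, North-Holland, 1973.

\bibitem{CF} X. Cao and M. Fuest, Finite-time blow-up in fully parabolic quasilinear Keller--Segel systems with supercritical exponents, arXiv:2409.19388.

\bibitem{CHVY} J. A. Carrillo, S. Hittmeir, B. Volzone and Y. Yao, Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics, Invent. Math. 218 (2019), 889--977.

\bibitem{CW} L. Chen and J. Wang, Exact criterion for global existence and blow up to a degenerate Keller--Segel system, Doc. Math. 19 (2014), 103--120.

\bibitem{CJL} X. Chen, A. J\"ungel and J.-G. Liu, A note on Aubin--Lions--Dubinski\u\i\ lemmas, Acta Appl. Math. 133 (2014), 33--43.

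\bibitem{CS} T. Cie\'slak and C. Stinner, Finite-time blowup and global-in-time unbounded solutions to a parabolic-parabolic quasilinear Keller--Segel system in higher dimensions, J. Differential Equations 252 (2012), 5832--5851.

\bibitem{HIY} T. Hashira, S. Ishida and T. Yokota, Finite-time blow-up for quasilinear degenerate Keller--Segel systems of parabolic-parabolic type, J. Differential Equations 264 (2018), 6459--6485.

\bibitem{HP} M. Hieber and J. Pr\"uss, Heat kernels and maximal $L^p$-$L^q$ estimates for parabolic evolution equations, Comm. Partial Differential Equations 22 (1997), 1647--1669.

\bibitem{IK} J. H. Irving and J. G. Kirkwood, The statistical mechanical theory of transport processes IV, J. Chem. Phys. 18 (1950), 817--829.

\bibitem{KNO} A. Kimijima, K. Nakagawa and T. Ogawa, Threshold of global behavior of solutions to a degenerate drift-diffusion system in between two critical exponents, Calc. Var. Partial Differential Equations 53 (2015), 441--472.

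\bibitem{LM} Ph. Lauren\c cot and N. Mizoguchi, Finite time blowup for the parabolic-parabolic Keller--Segel system with critical diffusion, Ann. Inst. H. Poincar\'e C 34 (2017), 197--220.

\bibitem{LW} K. Lin (joint work with S. Wang), Blow-up criterion for a degenerate fully parabolic chemotaxis system, lecture at the BIRS-IASM workshop 24w5503, September 2024.

\bibitem{LZ} K. Lin and W. Zhang, Finite-time blow-up criterion for the fully parabolic Keller--Segel system in higher dimension, arXiv:2612.01090.

\bibitem{Mi} N. Mizoguchi, Criterion on initial energy for finite-time blowup in parabolic-parabolic Keller--Segel system, SIAM J. Math. Anal. 52 (2020), 5840--5864.

\bibitem{PS} L. E. Payne and D. H. Sattinger, Saddle points and instability of nonlinear hyperbolic equations, Israel J. Math. 22 (1975), 273--303.

\bibitem{S} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e C 35 (2018), 1209--1234.

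\bibitem{WLC} J. Wang, Y. Li and L. Chen, Supercritical degenerate parabolic-parabolic Keller--Segel system: existence criterion given by the best constant in Sobolev's inequality, Z. Angew. Math. Phys. 70 (2019); arXiv:1801.03475.

\bibitem{W} M. Winkler, Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system, J. Math. Pures Appl. 100 (2013), 748--767.

\end{thebibliography}
\end{document}
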